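\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\HH}{HH}
\newcommand{\uMCM}{\underline{\MCM}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hc}{\hat c}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ps}[1]{k[\![#1]\!]}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\cals}{\mathcal S}
\newcommand{\caln}{\mathcal N}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
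\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Branched covers and the central charge]{Sharp forms of theorems of
Herzog--Popescu and Dugas--Leuschke for Brieskorn--Pham singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dugas and Leuschke approximate a maximal Cohen--Macaulay module $N$ over a
branched cover $f+y^a$ by the first syzygy of $N/y^jN$. They deduce a bound,
linear in the exponents, for the dimension of the singularity category of
$x_1^{a_1}+\dots+x_n^{a_n}$. We show that for these polynomials, in
characteristic zero, the number $\hc=\sum(1-2/a_i)$ governs both the splitting
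of the approximations and the dimension. The dimension is at most
$\lfloor\hc\rfloor$, with equality if $\hc$ is not an integer or if the
exponents are equal. The proof also gives Orlov's dimension conjecture for
Calabi--Yau Fermat hypersurfaces. Over $\CC$, we deduce equality for all
remaining exponents from the Hodge conjecture for CM abelian varieties, a proof
of which was recently announced.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, let $f$ be a
non-zero power series over $k$ without constant term, and let $R^\#$ be the
hypersurface ring defined by $f+y^a$. Write $\Sigma_j$ for the additive closure
of the first syzygies over $R^\#$ of the maximal Cohen--Macaulay (MCM) modules
over $R^\#/(y^j)$. We begin with two results of Dugas and Leuschke.

\begin{theorem}[{\cite[Theorem A, Corollary 2.8]{DL}}]\label{thm:DL1}
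The category $\Sigma_j$ is functorially finite in $\MCM(R^\#)$, and a MCM module
$N$ has a right $\Sigma_j$-approximation
\begin{equation}\label{eq:approx}
0\to\Omega N\to\Omega(N/y^jN)\to N\to0 .
\end{equation}
It splits if and only if $y^j$ acts as zero on $N$ in the stable category.
\end{theorem}

By the theorems of Kn\"orrer \cite{Kn} and Herzog--Popescu \cite{HP}, the
sequence always splits for $j=a-1$. This leads to a bound on dimension in the
sense of Rouquier \cite{Ro}.

\begin{theorem}[{\cite[Corollary 4.7]{DL}}]\label{thm:DL2}
If $f$ has finite CM type, then the stable category of MCM modules over the
hypersurface $f+y_1^{a_1}+\dots+y_r^{a_r}$ has dimension at most $\sum(a_i-2)$.
\end{theorem}

Two questions remain: for which $j$ does \eqref{eq:approx} always split, and
what is the true dimension? Both concern a single chain of ideals. For a power
series ring $S\ni f$ and $r\geq-1$, define the \emph{level ideal}
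$\fa_r(f)=\fa_r(S,f)$ to be the set of $u\in S$ with the following property:
there is $G\in\uMCM(S/(f))$ such that, on every object, multiplication by $u$
factors through an object of $\gen G_r$. Here $\gen G_r$ consists of the objects
built from $G$ by sums, shifts, summands and at most $r$ cones, and
$\gen G_{-1}=0$. Thus $\fa_{-1}(f)$ is the annihilator of the stable category,
and the dimension is the least $r\geq0$ with $1\in\fa_r(f)$.

We compute these ideals for a Brieskorn--Pham polynomial, up to the monomials of
one degree. Set
\[
f=x_1^{a_1}+\dots+x_n^{a_n}\quad(a_i\geq2),\qquad
R=\ps{x_1,\dots,x_n}/(f),\qquad
\hc=\sum_{i=1}^n\Bigl(1-\frac2{a_i}\Bigr).
\]
The number $\hc$ is called the central charge of $f$.

\begin{main}\label{thm:A}
For each $r\geq-1$, the ideal $\fa_r(f)$ is generated by monomials and contains
every $x_i^{a_i-1}$. If $u=\prod x_i^{e_i}$ with $0\leq e_i\leq a_i-2$, then
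\[
u\in\fa_r(f)\ \text{ if }\ \hc-2\sum\frac{e_i}{a_i}<r+1,\qquad
u\notin\fa_r(f)\ \text{ if }\ \hc-2\sum\frac{e_i}{a_i}>r+1 .
\]
\end{main}

The first application takes $r=-1$ and sharpens the Herzog--Popescu exponent.
Regard $R$ as a branched cover with $y=x_n$ and $a=a_n$, and let
$1\leq j\leq a-2$. Then $\Sigma_j=\MCM(R)$ if $j>a\hc/2$, and
$\Sigma_j\neq\MCM(R)$ if $j<a\hc/2$. The second application takes $u=1$, where
we can also treat the boundary case.

\begin{main}\label{thm:B}
Let $R$ and $\hc$ be as above.
\begin{enumerate}[\quad(i)]
\item We have $\lceil\hc\rceil-1\leq\dim\uMCM(R)\leq\lfloor\hc\rfloor$. In
particular $\dim\uMCM(R)=\lfloor\hc\rfloor$ if $\hc\notin\ZZ$.
\item We have $\dim\uMCM(R)=\lfloor\hc\rfloor$ if all the $a_i$ are equal. The
same holds if the numbers $1/a_i$, together with some copies of $1/2$, can be
divided into blocks each of sum $1$.
\item Let $k=\CC$, and assume the Hodge conjecture for abelian varieties with
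complex multiplication. Then $\dim\uMCM(R)=\lfloor\hc\rfloor$ for all exponents.
\end{enumerate}
\end{main}

The assumption in (iii) is the main theorem of the recent preprint \cite{OAI},
whose proof we have not checked. Nothing else in this paper depends on it.

The closest earlier results concern the graded category. Ballard, Favero and
Katzarkov \cite[\S5]{BFK3} bound its dimension by viewing it as a tensor product
of Dynkin quivers, which gives in particular the upper bound $n-1$. Elagin
\cite{El} computes it for several sums of at most six cubes or four fourth
powers. Elagin and Lunts \cite{EL} conjecture a general upper bound by the Serre
dimension, which here is $\hc$. For $n=2$ and $r=-1$, Theorem~\ref{thm:A} is
contained in Esentepe's theorem \cite{Es} that the annihilator is the conductor.
Our upper bound carries over to the graded category, where it proves Orlov's
conjecture \cite{Or2} for, among others, the Fermat quintic threefold
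(Corollary~\ref{cor:orlov}).

Section~\ref{sec:resolve} extends Theorem~\ref{thm:DL1} to iterated covers and
replaces the bound in Theorem~\ref{thm:DL2} by $r$. Section~\ref{sec:moves}
gives moves that change the polynomial and the monomial without raising the
level. The main point, proved in Section~\ref{sec:compare}, is that these moves
lead from any pair to any pair of larger central charge. So it is enough to
compute a few special cases, which we do in Section~\ref{sec:dim}.
Section~\ref{sec:integral} proves Theorem~\ref{thm:B}(iii).

\begin{notation*}
We identify $\uMCM(S/(f))$ with the singularity category \cite{Bu} and with the
homotopy category of matrix factorizations of $f$. A matrix factorization is a
finite free $\ZZ/2$-graded $S$-module with an odd endomorphism $D$ such that
$D^2=f$. A morphism is a \emph{$G$-ghost} if every functor $\Hom(G[i],-)$ kills
it.
\end{notation*}

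\section{Resolving MCM modules over iterated covers}\label{sec:resolve}

The existence of approximations needs neither a hypersurface nor a principal
ideal. It follows from a standard adjunction argument.

\begin{proposition}\label{prop:approx}
Let $Q$ be a Gorenstein local ring and $I$ a perfect ideal of grade $r\geq1$.
Then $\add\{\Omega^r_QX\mid X\in\MCM(Q/I)\}$ is functorially finite in
$\MCM(Q)$. Up to free summands, right and left approximations of $N$ are
\[
\Omega^r\Ext^r_Q(Q/I,N)\to N\qquad\text{and}\qquad
N\to\Omega^r(N'/IN'),\quad N'=\Omega^{-r}N .
\]
\end{proposition}

\begin{proof}
Put $E=\Ext^r_Q(Q/I,N)$. Since $I$ is perfect, $\mathrm{RHom}_Q(Q/I,N)=E[-r]$
and $Q/I\otimes^{\mathrm L}N'=N'/IN'$. So $E$ and $N'/IN'$ have resolutions of
length $r$ by MCM $Q$-modules, and are MCM over $Q/I$. Let $X\in\MCM(Q/I)$.
Every stable map $\Omega^rX\to N$ comes from $\Ext^r_Q(X,N)=\Hom(X,E)$, so it
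factors through $\Omega^rE$. Every stable map $N\to\Omega^rX$ comes from a
homomorphism $N'\to X$, because $N'$ is MCM, and this factors through $N'/IN'$.
Adding free summands turns these stable approximations into approximations in
$\MCM(Q)$.
\end{proof}

Now let $R_0=\ps x/(f_0)$ for any non-zero non-unit $f_0$, and let
\[
R_r=\ps{x,y_1,\dots,y_r}/(f_0+y_1^{a_1}+\dots+y_r^{a_r}).
\]
Proposition~\ref{prop:approx} applies to the powers of $(y_1,\dots,y_r)$, that
is, to the categories $\Sigma^r_j$ of \cite[\S4]{DL}. For generation it is
better to use the quotients of $N$ by all powers of the $y_i$ at once. Call an
$R_r$-module \emph{induced} if it is a finite sum of modules
\[
V\otimes_kk[y]/(y_1^{p_1},\dots,y_r^{p_r}),\qquad
V\in\MCM(R_0),\quad 1\leq p_i\leq a_i .
\]

\begin{theorem}\label{thm:resolve}
For every MCM $R_r$-module $N$ there is an exact sequence
\[
0\to W\to C^0\to\dots\to C^r\to0
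\]
in which the $C^i$ are induced and $N$ is stably a direct summand of
$\Omega^rW$. In particular, if $R_0$ has finite CM type then
$\dim\uMCM(R_r)\leq r$.
\end{theorem}

\begin{proof}
Let $P=k[y,y']/(y^a-y'^a)$ and $\fn=(y,y')$. There are exact sequences of
$P$-modules
\begin{gather}
0\to P/\fn^a\to\bigoplus_{p=1}^aP/(y^p,y'^{\,a+1-p})
\to\bigoplus_{p=1}^{a-1}P/(y^p,y'^{\,a-p})\to0,\label{eq:box}\\
0\to\bigoplus_{\zeta^a=1}P/(y-\zeta y')\to P\to P/\fn^a\to0.\label{eq:twist}
\end{gather}
The maps in \eqref{eq:box} are the diagonal and
$(m_p)\mapsto(m_p-m_{p+1})$. In bidegree $(i,j)$ with $i+j<a$, this is the exact
sequence $0\to k\to k^{a-i-j}\to k^{a-i-j-1}\to0$, and in the other bidegrees it
vanishes. For \eqref{eq:twist}, the map $P\to\prod_\zeta k[y']$ with
$y\mapsto(\zeta y')_\zeta$ is bijective in degrees at least $a-1$, by the
Vandermonde determinant. It therefore identifies $\fn^a$ with
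$\prod_\zeta y'^ak[y']$.

Let $P_i$ be this ring for $a=a_i$. For a module $U$ over $\bigotimes_iP_i$, put
$\Theta(U)=N\otimes_{k[y']}U$, where $y'_i$ acts on $N$ as $y_i$. This is an
$R_r$-module, with $x$ acting through $N$ and $y$ through $U$. The sequence
$y_1,\dots,y_r$ is $N$-regular, so $N$ is flat over $k[y']$ and $\Theta$ is
exact. Set $W=\Theta(\bigotimes P_i/\fn_i^{a_i})$.

Apply $\Theta$ to the tensor product over $k$ of the coresolutions
\eqref{eq:box}. This gives a coresolution of $W$ of length $r$. Its terms are
induced, because $N/(y_1^{q_1},\dots,y_r^{q_r})N$ is a MCM $R_0$-module when
$1\leq q_i\leq a_i$.

In the same way \eqref{eq:twist} gives a resolution of $W$ of length $r$. Its
last term is the sum of the twists $N^\zeta$ of $N$ by the automorphisms
$y_i\mapsto\zeta_iy_i$, and so has $N$ as a summand. The other terms are sums of
modules $R_r\otimes_{R_J}N^\zeta$ with $J\neq\emptyset$, where $R_J$ is the
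complete subring generated by $x$, the $y_i^{a_i}$ for $i\in J$, and the $y_i$
for $i\notin J$. Since $R_J$ is regular, $N^\zeta$ is free over it, and these
terms are free over $R_r$. This proves the first statement.

If $R_0$ has finite CM type, all induced modules lie in $\add G$ for one module
$G$. Then $W$, and hence $N$, lies in $\gen G_r$ in the singularity category.
\end{proof}

\section{Level ideals and finite extensions}\label{sec:moves}

The set $\fa_r(S,f)$ is an ideal, since two choices of $G$ can be replaced by
their sum. We will often use that an exact functor $\Phi$ sends $\gen G_r$ into
$\gen{\Phi G}_r$.

\begin{lemma}\label{lem:monomial}
If $f=\sum x_i^{a_i}$, then $\fa_r(f)$ is a monomial ideal containing each
$x_i^{a_i-1}$.
\end{lemma}

\begin{proof}
Differentiating $D^2=f$ shows that the partial derivatives of $f$ lie in
$\fa_{-1}(f)$. Also $\fa_r(f)$ is stable under $\prod\mu_{a_i}$, which fixes
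$f$. The monomials with all $e_i\leq a_i-2$ have distinct characters under this
group.
\end{proof}

\begin{lemma}\label{lem:square}
For $u\in S$, we have $u\in\fa_r(S,f)$ if and only if
$u\in\fa_r(S[\![z]\!],f+z^2)$.
\end{lemma}

\begin{proof}
Tensoring with the factorization $(z,z)$ and setting $z=0$ are exact $S$-linear
functors between the two categories. Either composite sends $X$ to
$X\oplus X[1]$, by \cite{Kn}.
\end{proof}

The next lemma uses the Noether different, as does the proof of the
Herzog--Popescu theorem.

\begin{lemma}\label{lem:transfer}
Let $A=\ps{v_1,\dots,v_n}\subseteq B=\ps{x_1,\dots,x_n}$ be a finite extension,
and put $J=\det(\partial v_i/\partial x_j)$. Let $f,u\in A$ and
$b\in B\setminus(v_1,\dots,v_n)B$. Then
\[
bu\in\fa_r(B,f)\ \Longrightarrow\ u\in\fa_r(A,f)\ \Longrightarrow\
Ju\in\fa_r(B,f).
\]
\end{lemma}

\begin{proof}
Since $B$ is free over $A$, extension and restriction of scalars are exact
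functors on matrix factorizations. The element $b$ belongs to a basis, so there
is an $A$-linear map $\pi\colon B\to A$ with $\pi(b)=1$. For a factorization $M$
over $A$, the composite
\[
M\to B\otimes_AM\xrightarrow{\ bu\ }B\otimes_AM\xrightarrow{\pi\otimes1}M
\]
is multiplication by $u$. This gives the first implication.

Write $v_i(x)-v_i(x')=\sum_jc_{ij}(x_j-x_j')$, and let $\delta$ be the image of
$\det(c_{ij})$ in $B\otimes_AB$. By Cramer's rule each $x_j-x'_j$ kills
$\delta$, and the multiplication map sends $\delta$ to $J$. So for a
factorization $N$ over $B$, the rule $m\mapsto\delta(1\otimes m)$ is a
$B$-linear morphism $N\to B\otimes_AN$, and the composite
\[
N\to B\otimes_AN\xrightarrow{1\otimes u}B\otimes_AN\to N
\]
is multiplication by $Ju$. This gives the second implication.
\end{proof}

\begin{definition}
A \emph{list} is a non-empty finite multiset $\alpha=(\alpha_1,\dots,\alpha_n)$
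of rational numbers in $(0,1)$. Put $\hc(\alpha)=\sum(1-2\alpha_i)$. Choose
positive integers $a_i$ with $a_i\alpha_i\in\ZZ$, and define the \emph{level}
\[
\lambda(\alpha)=\inf\Bigl\{r\geq-1\ \Big|\
\prod x_i^{a_i\alpha_i-1}\in\fa_r\Bigl(\sum x_i^{a_i}\Bigr)\Bigr\}.
\]
\end{definition}

The level does not depend on the $a_i$: apply Lemma~\ref{lem:transfer} to the
substitution $x_i=y^e$, with $b=y^{e-1}$ and $J=eb$.

Parts (iii) and (iv) below parallel the reflection and multiplication formulas
for the gamma function. The identity behind (iv) is the one that defines Aoki's
standard cycles on Fermat varieties \cite{Ao}. Correspondences between
polynomials of equal central charge also appear as the orbifold equivalences of
\cite{CRR}.

\begin{proposition}\label{prop:moves}
The level of a list has the following properties.
\begin{enumerate}[\quad(i)]
\item It does not increase when an entry is increased.
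\item It is unchanged by adjoining an entry $1/2$.
\item It is unchanged by adjoining two entries $\theta$ and $1-\theta$.
\item For $d\geq2$, it is unchanged when an entry $\theta$ is replaced by the
$d$ entries
\[
\frac\theta d,\ \frac{\theta+1}d,\ \dots,\ \frac{\theta+d-1}d .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) holds because $\fa_r$ is an ideal, and (ii) is Lemma~\ref{lem:square}.
For the rest write $\theta=s/m$. Let $z$, $f_0(z)$ and $u_0(z)$ be the
variables, polynomial and monomial belonging to the unchanged entries.

(iii) After rescaling a variable, the longer list corresponds to
$f=f_0+x^m-y^m$ in $B=\ps{x,y,z}$ and the monomial $bu_0$, where
$b=x^{s-1}y^{m-s-1}$. Let
\[
A=\ps{v,w,z},\qquad v=x-y,\qquad w=(x^m-y^m)/(x-y).
\]
Then $f=f_0+vw$, and $b$ is non-zero in $B/(v,w,z)=k[x]/(x^{m-1})$. The Jacobian
$J=m\sum_{i=0}^{m-2}x^iy^{m-2-i}$ contains the monomial $b$. By
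Lemmas~\ref{lem:transfer} and~\ref{lem:monomial}, $bu_0\in\fa_r(B,f)$ if and
only if $u_0\in\fa_r(A,f_0+vw)$. Now apply Lemma~\ref{lem:square} twice.

(iv) Let $B=\ps{x_1,\dots,x_d,z}$, $X_i=x_i^m$, $w=x_1\cdots x_d$ and
$b=\prod X_i^{i-1}$. The longer list corresponds to $f=f_0+\sum X_i^d$ and the
monomial $bw^{s-1}u_0$. Let $e_j$ be the elementary symmetric polynomials in the
$X_i$, so that $e_d=w^m$, and let $A=\ps{e_1,\dots,e_{d-1},w,z}$. Newton's
identities give
\[
\sum X_i^d=(-1)^{d-1}d\,w^m+q,\qquad
q=(-1)^d\frac d2\sum_{j=1}^{d-1}e_je_{d-j}+\cdots,
\]
where the omitted terms are products of at least three of $e_1,\dots,e_{d-1}$.
Sort the terms of $q$ by their least index. This writes $q$ as
$\sum_{j<d/2}e_j\tilde e_{d-j}$, plus $\frac d2e_{d/2}^2$ if $d$ is even. Here
$\tilde e_i$ is a non-zero multiple of $e_i$ plus a polynomial in
$e_1,\dots,e_{i-1}$. So $q$ is a sum of $d-1$ squares in suitable coordinates.
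By Lemma~\ref{lem:square}, the original list has level at most $r$ if and only
if $w^{s-1}u_0\in\fa_r(A,f)$.

The chain rule gives $J=\pm m^{d-1}\prod_{i<j}(X_j-X_i)$, which contains the
monomial $b$. Grade $B$ by the exponents of the $x_i$ modulo $m$. The part of
degree zero of the ideal $(e_1,\dots,e_{d-1},w,z)B$ is the ideal
$(e_1,\dots,e_d,z)$ of $\ps{X,z}$. It does not contain $b$, which belongs to the
standard monomial basis of $k[X]$ over the symmetric polynomials. By
Lemmas~\ref{lem:transfer} and~\ref{lem:monomial}, $w^{s-1}u_0\in\fa_r(A,f)$ if
and only if $bw^{s-1}u_0\in\fa_r(B,f)$.
\end{proof}

\section{Comparison of lists}\label{sec:compare}

This section uses nothing about $\lambda$ beyond Proposition~\ref{prop:moves}.
Our goal is Theorem~\ref{thm:monotone}, which says that $\lambda$ increases with
$\hc$. We deduce it from a statement about step functions.

Let $\TT=\RR/\ZZ$ and $T_d(x)=dx$ for $d\geq1$. Let $\cals$ be the group of
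functions on the irrational points of $\TT$ generated by the indicator functions
$1_{(\alpha,\beta)}$ with $0<\alpha<\beta<1$ rational. These functions are
integer-valued and vanish near $0$. Let $\caln\subseteq\cals$ be the subgroup
generated by all $\phi\circ T_d-\phi$.

\begin{theorem}\label{thm:compare}
If $\phi\in\cals$ and $\int\phi>0$, then $\phi$ is congruent modulo $\caln$ to a
non-negative function.
\end{theorem}

We need this for $\phi$ itself, and not just for a multiple of $\phi$. The proof
is a matching argument. The idea of obtaining short augmenting paths from
subexponential growth is that of the comparison theorem of Downarowicz and Zhang
\cite{DZ}. Our space is not compact, so we give the details.

We first make the maps $T_d$ invertible. Let $Z$ be the set of homomorphisms
$\chi\colon\QQ\to\TT$ with $\chi(1)$ irrational. The multiplicative group
$\Gamma=\QQ_{>0}$ acts by $(\gamma\chi)(t)=\chi(\gamma t)$. The action is free,
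since $(\gamma-1)\QQ=\QQ$ for $\gamma\neq1$. For $t\neq0$, evaluation at $t$
maps $Z$ onto the irrational points of $\TT$.

Call a function on $Z$ \emph{elementary} if it has the form
$\chi\mapsto\phi(\chi(t))$ with $\phi\in\cals$ and $t\in\Gamma$. The pairs
$(\phi,t)$ and $(\phi\circ T_d,t/d)$ give the same function, so finitely many
elementary functions can be written with a common $t$. It follows that taking
the class of $\phi$ is a well-defined $\Gamma$-invariant homomorphism from
elementary functions to $\cals/\caln$. In particular an elementary function has
an integral, namely $\int\phi$. Call a subset of $Z$ elementary if its indicator
function is. Such sets are closed under translation by $\Gamma$, finite unions,
intersections and differences.

\begin{lemma}\label{lem:action}
Let $Y$ be an elementary set.
\begin{enumerate}[\quad(i)]
\item Finitely many translates of any non-empty elementary set $Y'$ cover $Y$.
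\item Given a finite set $F\subseteq\Gamma\setminus\{1\}$, there is a finite
partition of $Y$ into elementary sets $Y_i$ with $\gamma Y_i\cap Y_i=\emptyset$
for all $\gamma\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t\in\Gamma$ and $\eta>0$ with $\chi(t)\in[\eta,1-\eta]$ for all
$\chi\in Y$.

(i) The set $Y'$ contains $\{\chi\mid\chi(t')\in I\}$ for some $t'\in\Gamma$ and
some open interval $I$. Take an integer $q>1/|I|$ and put $d=q!$. The compact
set $K=T_d^{-1}[\eta,1-\eta]$ has no point of order at most $q$. So each point
of $K$ has a positive multiple in $I$, and by compactness finitely many
multipliers $e$ suffice. For $\chi\in Y$ we have $\chi(t/d)\in K$. Hence
$\gamma\chi\in Y'$ for one of the numbers $\gamma=et/(dt')$.

(ii) Put $t_\gamma=t/(\gamma-1)$, so that
$(\gamma\chi)(t_\gamma)-\chi(t_\gamma)=\chi(t)$. Cut $\TT$ at rational points
into arcs shorter than $\eta$. Partition $Y$ according to the arcs that contain
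the points $\chi(t_\gamma)$, $\gamma\in F$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\mu$ be a $\Gamma$-invariant homomorphism from elementary functions to
$\RR$ that is non-negative on non-negative functions. Then $\mu$ is a multiple
of the integral.
\end{lemma}

\begin{proof}
We may regard $\mu$ as a positive functional on $\cals$ that kills $\caln$. By
uniform approximation it defines a Radon measure $\nu$ on $(0,1)$, and
$\int\phi\circ T_d\,d\nu=\int\phi\,d\nu$ for all continuous $\phi$ of compact
support. So $\int\phi\,d\nu$ is also the integral of each average
$\frac1N\sum_{d\leq N}\phi(dx)$. As $N\to\infty$, this average tends to the mean
of $\phi$ over the closed subgroup generated by $x$.

Take $\phi\geq0$ with $\phi=1$ on $[1/4,3/4]$. Its mean over every non-trivial
closed subgroup is at least $1/3$, so $\nu$ is finite by Fatou's lemma. Monotone
convergence gives $\nu(T_d^{-1}(0,1))=\nu((0,1))$ for all $d$, so the rational
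points have measure zero. Dominated convergence now gives
$\int\phi\,d\nu=\nu((0,1))\int\phi\,dx$ for every continuous $\phi$ of compact
support. Finally, squeeze a step function between continuous functions.
\end{proof}

For a function $\psi$ on $Z$ and a finite set $Y\subseteq Z$, write
$\psi(Y)=\sum_{\chi\in Y}\psi(\chi)$.

\begin{lemma}\label{lem:hall}
Let $a,b\geq0$ be elementary functions, and let $\rho>1$ satisfy
$\rho\int a<\int b$. There is a finite set $F\subseteq\Gamma$ such that
$b(FY)\geq\rho\,a(Y)$ for every finite set $Y\subseteq Z$.
\end{lemma}

\begin{proof}
Exhaust $\Gamma$ by finite sets $F_j\ni1$ with $F_jF_j\subseteq F_{j+1}$. If the
lemma fails, there are finite sets $Y_n$ with $b(F_{n+2}Y_n)<\rho\,a(Y_n)$.
Define
\[
\mu_n(\psi)=\frac1{n\,a(Y_n)}\sum_{j=1}^n\psi(F_jY_n).
\]
Then $\mu_n(a)\geq1$ and $\mu_n(b)\leq\rho$.

Let $\psi\geq0$ be elementary. By Lemma~\ref{lem:action}(i),
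$\psi\leq\sum_{i=1}^Nb\circ\gamma_i$ for some $\gamma_i\in\Gamma$. Thus
$\psi(F_{n+1}Y_n)\leq N\rho\,a(Y_n)$ for large $n$, and $\mu_n(\psi)$ is
bounded. For fixed $\gamma$ we have
$(\psi\circ\gamma)(F_jY_n)\leq\psi(F_{j+1}Y_n)$ as soon as $\gamma\in F_j$.
Combining this with the previous bound, for $\psi$ and for $\psi\circ\gamma$,
gives $\mu_n(\psi\circ\gamma)\leq\mu_n(\psi)+O(1/n)$.

There are countably many elementary functions, so a subsequence of the $\mu_n$
converges pointwise. Applying the last inequality to $\gamma$ and $\gamma^{-1}$
shows that the limit $\mu$ is invariant. It satisfies $\mu(a)\geq1$ and
$\mu(b)\leq\rho$, which contradicts Lemma~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Write the function $\chi\mapsto\phi(\chi(1))$ as $b-a$ with $a,b\geq0$
elementary. Choose $\rho$ and $F$ as in Lemma~\ref{lem:hall}, and enlarge $F$ so
that $1\in F=F^{-1}$. Form the bipartite graph on
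\[
\mathcal A=\{(\chi,i)\mid1\leq i\leq a(\chi)\},\qquad
\mathcal B=\{(\chi,j)\mid1\leq j\leq b(\chi)\},
\]
in which $(\chi,i)\in\mathcal A$ is joined to each
$(\gamma\chi,j)\in\mathcal B$ with $\gamma\in F$. Every finite
$W\subseteq\mathcal A$ has at least $\rho|W|$ neighbours.

Given a matching, let $Y_{ij\gamma}$ be the set of $\chi$ for which $(\chi,i)$
is matched to $(\gamma\chi,j)$. Call the matching elementary if all these sets
are. It suffices to find an elementary matching that covers $\mathcal A$.
Indeed, then $a=\sum1_{Y_{ij\gamma}}$, so $b-a$ has the same class as
$b-\sum1_{\gamma Y_{ij\gamma}}\geq0$.

We claim that there is a constant $K$ such that, for any matching, each
unmatched $v\in\mathcal A$ is the start of an augmenting path of length at most
$K$. Let $W_s\subseteq\mathcal A$ be the set of vertices reached from $v$ by
alternating paths of length at most $2s$. Suppose that no augmenting path from
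$v$ has length at most $2s+1$. Then every neighbour of $W_s$ is matched to a
vertex of $W_{s+1}$, so $|W_{s+1}|\geq\rho|W_s|$. On the other hand $\Gamma$ is
commutative, so
\[
|W_s|\leq\max(a)\,|F^{2s}|\leq\max(a)\,(2s+1)^{|F|}.
\]
Since $\rho^s$ eventually exceeds this polynomial, the claim follows.

By Lemma~\ref{lem:action}(ii), we can partition $\mathcal A$ into finitely many
classes $Y\times\{i\}$, with $Y$ elementary and disjoint from its translates by
$F^{2K}\setminus\{1\}$. Distinct vertices of one class are at distance greater
than $2K$. A path of length at most $K$ is determined by its starting point and
its \emph{type}, the sequence of indices and elements of $F$ that it uses. Fix
an ordering of the finitely many types.

Start with the empty matching and treat the classes in turn. For each unmatched
vertex of the current class, take the augmenting path from it of least type.
These paths are disjoint, so we can augment along all of them at once. The
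starting points that use a given type form a subset of $Y$ defined by finitely
many conditions of membership in translates of elementary sets. This subset is
elementary, and hence so is the new matching. Augmenting never uncovers a
vertex, so the final matching covers $\mathcal A$.
\end{proof}

\begin{theorem}\label{thm:monotone}
If $\alpha$ and $\beta$ are lists with $\hc(\alpha)<\hc(\beta)$, then
$\lambda(\alpha)\leq\lambda(\beta)$.
\end{theorem}

\begin{proof}
For rational $\theta\in(0,1)$ put $\phi_\theta=1_{(\theta,1)}-1_{(1/2,1)}$. The
$\phi_\theta$ with $\theta\neq1/2$ form a basis of $\cals$, and
$\int\phi_\theta=1/2-\theta$. By Proposition~\ref{prop:moves}(ii) and (iii), the
formula
\[
\Lambda\Bigl(\sum_i\phi_{\theta_i}-\sum_j\phi_{\eta_j}\Bigr)
=\lambda\bigl(\tfrac12,\theta_1,\theta_2,\dots,1-\eta_1,1-\eta_2,\dots\bigr)
\]
gives a well-defined function on $\cals$. Adding
$1_{(\theta,\eta)}=\phi_\theta-\phi_\eta$ to the argument adjoins the entries
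$\theta$ and $1-\eta$. By (i) and (iii) this does not lower the level, so
$\Lambda$ is order-preserving.

Applying (iv) to these two entries replaces them by $(\theta+i)/d$ and
$1-(\eta+i)/d$ for $0\leq i<d$. These are the entries that correspond to
$1_{(\theta,\eta)}\circ T_d$. Hence $\Lambda$ is constant on cosets of $\caln$.
Now apply Theorem~\ref{thm:compare} to
$\sum\phi_{\beta_j}-\sum\phi_{\alpha_i}$, whose integral is
$(\hc(\beta)-\hc(\alpha))/2$.
\end{proof}

\section{The dimension of the stable category}\label{sec:dim}

Theorem~\ref{thm:resolve} supplies lists of small level, and we now need lists
of large level. By the ghost lemma \cite[\S2]{BFK1}, a composite of $m$
$G$-ghosts kills every map from an object of $\gen G_{m-1}$. This gives the
following criterion.

\begin{lemma}\label{lem:ghost}
Suppose that for every $G$ there is a morphism $h$ with $uh\neq0$ that is a sum
of composites of $m$ $G$-ghosts. Then $u\notin\fa_{m-1}(f)$. \qed
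\end{lemma}

As in the lower bounds of Rouquier \cite{Ro} and Oppermann \cite{Op}, the ghosts
will be first-order deformations of a general member of a family.

\begin{proposition}\label{prop:blocks}
If the list $\alpha$ is a disjoint union of blocks each of sum $1$, then
$\lambda(\alpha)\geq\hc(\alpha)$.
\end{proposition}

\begin{proof}
Let $L$ be a common denominator, and put $m=\hc(\alpha)$, $S=\ps y$,
$f=\sum y_i^L$ and $u=\prod y_i^{L\alpha_i-1}$. In each block $B$ choose
distinct indices $o(B)$ and $o'(B)$, and write $z_B=y_{o(B)}$. Let $I$ be the
set of indices other than the $o(B)$, and obtain $I_0$ from $I$ by removing the
$o'(B)$. Then $|I_0|=m$.

Let $T\subseteq(k^\times)^I$ be defined by the equations
$1+\sum_{i\in B\cap I}s_i^L=0$, one for each block. It is smooth, with \'etale
coordinates $s_j$ and dual derivations $\partial_j$ for $j\in I_0$. For
$i\in B\cap I$ put
\[
\ell_i=y_i-s_iz_B,\qquad p_i=(y_i^L-s_i^Lz_B^L)/\ell_i .
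\]
Then $f=\sum\ell_ip_i$. Let $E$ be the exterior algebra over
$S\otimes_k\calo(T)$ on generators $\theta_i$, $i\in I$, and let $\theta_i^*$ be
the contractions. The operator $D=\sum(\ell_i\theta_i+p_i\theta_i^*)$ makes $E$
a family of factorizations $E_t$ of $f$, for $t\in T$. Since $\partial_jf=0$,
each $\kappa_j=\partial_jD$ gives a morphism $E_t\to E_t[1]$. Let $h$ be their
product, in some order.

We first show that $uh\neq0$ for every $t$. Let $\mathfrak b\subseteq S$ be
generated by the $\ell_i$ and the $z_B^{L-1}$. It contains all forms of degree
$L-1$ in the variables of one block, including $p_i$ and $\partial_jp_i$. So $D$
and all null-homotopic maps have entries in $\mathfrak b$. Modulo $\mathfrak b$,
for $j\in B\cap I_0$, we have
\[
\kappa_j\equiv-z_B\bigl(\theta_j+\partial_j(s_{o'(B)})\theta_{o'(B)}\bigr).
\]
The monomial $u$ has degree $L-|B|$ in the variables of $B$. Hence the
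coefficient of $\prod_{j\in I_0}\theta_j$ in $uh(1)$ is congruent to a non-zero
scalar multiple of $\prod_Bz_B^{L-2}$, which is not in $\mathfrak b$.

Now fix $G$. The cohomology $H$ of the complex $\Hom(G\otimes\calo(T),E)$ is
killed by each $y_i^{L-1}$, so it is finitely generated over $\calo(T)$. Shrink
$T$ so that $H$ is free and the ideal of some point $t$ is generated by a
regular sequence. This sequence is regular on both the complex and $H$. So the
long exact sequences show that each map $G[i]\to E_t$ is homotopic to the
restriction of a chain map $\psi\colon G[i]\otimes\calo(T)\to E$.
Differentiating the equation $D\psi=\psi D_{G[i]}$ shows that $\kappa_j\psi$ is
null-homotopic. Thus each $\kappa_j$ is a $G$-ghost at $t$, and
Lemma~\ref{lem:ghost} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first sentence is Lemma~\ref{lem:monomial}. The monomial $u$ corresponds to
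the list $\alpha_i=(e_i+1)/a_i$, for which $\hc(\alpha)=\hc-2\sum e_i/a_i$. We
apply Theorem~\ref{thm:monotone} to $\alpha$ and a suitable list $\beta$.

Suppose $\hc(\alpha)<r+1$. If $r\geq0$, let $\beta$ consist of $r+1$ entries
$1/N$. Then $\lambda(\beta)\leq r$ by Theorem~\ref{thm:resolve}, with
$R_0=\ps x/(x^N)$. If $r=-1$, let $\beta$ be the single entry $(N+1)/(2N+1)$.
Then $\lambda(\beta)=-1$, because $x^N$ is null-homotopic on every factorization
$(x^i,x^{2N+1-i})$. In both cases $\hc(\beta)\to r+1$ as $N\to\infty$, so
$\lambda(\alpha)\leq r$.

Suppose $\hc(\alpha)>r+1$. Let $\beta$ consist of $r+3$ entries $1/(r+3)$. Then
$\hc(\beta)=r+1$, so $\lambda(\alpha)\geq\lambda(\beta)\geq r+1$ by
Proposition~\ref{prop:blocks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i) and (ii)]
Part (i) is the case $u=1$ of Theorem~\ref{thm:A}. The statement about blocks
follows from (i), Proposition~\ref{prop:moves}(ii) and
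Proposition~\ref{prop:blocks}. If all $a_i=a$ and $\hc\in\ZZ$, then $n$ is
congruent to $0$ or $a/2$ modulo $a$. So the list divides into blocks of sum
$1$, after adjoining $1/2$ in the second case.
\end{proof}

\begin{corollary}\label{cor:orlov}
Let $X\subseteq\mathbb P^{n-1}$ be the Fermat hypersurface of degree $a$, where
$3\leq n\leq a<2n$. Then $D^b(\operatorname{coh}X)$ has dimension $\dim X$.
\end{corollary}

\begin{proof}
Every extension, automorphism and change of coordinates used in
Section~\ref{sec:moves} is weighted homogeneous. For $R_0=\ps x/(x^N)$, the
generator in Theorem~\ref{thm:resolve} is graded. So the proof of the upper
bound is unchanged if the definition of $\fa_r$ requires $G$ to admit a
$\QQ$-grading. With the variables in degree $1$, a $\QQ$-graded module splits
according to the cosets of $\ZZ$. As $\lfloor\hc\rfloor=n-2$, we get
$\uMCM(R)=\gen G_{n-2}$ with $G$ graded by $\ZZ$.

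In the graded stable category $\mathcal G$, put
$G'=\bigoplus_{i=0}^{a-1}G(i)$. We have $(a)\cong[2]$, and ungraded morphism
spaces are the direct sums of the graded ones. So forgetting the grading is
faithful and takes $G'$-ghosts to $G$-ghosts. Hence every composite of $n-1$
$G'$-ghosts vanishes. By the converse of the ghost lemma \cite[\S2]{BFK1}, which
holds because $\mathcal G$ is Ext-finite, $\mathcal G=\gen{G'}_{n-2}$.

For $a\geq n$, the category $D^b(\operatorname{coh}X)$ is an admissible
subcategory of $\mathcal G$ \cite{Or1}, so its dimension is at most $n-2$. It is
at least $\dim X=n-2$ by \cite[\S7]{Ro}.
\end{proof}

\section{Integral central charge}\label{sec:integral}

Here $k=\CC$, and we prove Theorem~\ref{thm:B}(iii). We may assume that $m=\hc$
is a positive integer. After adding a square if necessary, $s=\sum1/a_i$ is an
integer and $m=n-2s$. Choose a common multiple $L\geq n$ of the $a_i$, and put
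\[
w_i=L/a_i,\qquad F=\sum y_i^L,\qquad u=\prod y_i^{w_i-1}.
\]
We must show that $u\notin\fa_{m-1}(F)$. The family of lines in
Proposition~\ref{prop:blocks} will be replaced by a family obtained from an
algebraic cycle.

Let $X\subseteq\mathbb P^{n-1}$ be defined by $F$, and write
$dy=dy_1\wedge\dots\wedge dy_n$. An endomorphism $h$ of degree $m$ in a dg
category has a class $[h]$ in the Hochschild homology group $\HH_{-m}$, and this
class is natural for dg functors. We use the following known facts.

\begin{enumerate}[\quad(a)]
\item \cite{Sh,SK} The primitive cohomology of $X$ is the sum of lines $V(b)$,
over $b\in(\ZZ/L)^n$ with all $b_i\neq0$ and $\sum b_i=0$. Take $0<b_i<L$ and
put $|b|=\sum b_i/L$. The group $\mu_L^n$ acts on $V(b)$ as it does on
$\prod y_i^{b_i-1}dy$, and $V(b)$ has Hodge type $(n-1-|b|,|b|-1)$. Also
$H^*(X,\QQ)$ is spanned by the images of algebraic correspondences from powers
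of the Fermat curve, whose Jacobian has complex multiplication.

\item \cite[Theorem 1.2]{MS} For smooth projective $Y$, the
Hochschild--Kostant--Rosenberg isomorphism, twisted by $\sqrt{\mathrm{td}_Y}$,
identifies $\HH_{-m}(Y)$ with $\bigoplus_{q-p=m}H^{p,q}(Y)$. Under it a
Fourier--Mukai functor acts by the correspondence
$\mathrm{ch}(\mathcal F)\sqrt{\mathrm{td}}$ of its kernel $\mathcal F$.

\item \cite{Or1} The functor
$E\mapsto\bigoplus_{i\geq0}\mathrm R\Gamma(X,E(i))$ embeds $D^b(X)$ as an
admissible subcategory of the category $\mathcal G$ of graded factorizations of
$F$. It therefore induces an injective $\mu_L^n$-equivariant map on Hochschild
homology.

\item \cite{PV}, \cite[\S5]{BFK2} Let $\operatorname{Jac}F=\CC[y]/(y_i^{L-1})$.
The group $\HH_*(\mathcal G)$ is the sum of
$(\operatorname{Jac}F\cdot dy)^{\mu_L}$ and of $L-1$ lines in degree $0$.
Projection to the first summand is $\mu_L^n$-equivariant and sends $[h]$ to
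$\pm\tau(h)\,dy$, where
\[
\tau(h)=\operatorname{str}\bigl(\partial_{y_n}D\cdots\partial_{y_1}D\cdot h\bigr)
\in\operatorname{Jac}F .
\]
The map $\tau$ vanishes on all null-homotopic maps, graded or not.
\end{enumerate}

\begin{lemma}\label{lem:generic}
Let $T$ be a smooth projective variety and $\Theta$ a dg functor from $D^b(T)$
to factorizations of $F$. Given $G$, there is a point $t\in T$ such that
$\Theta(\xi)$ is a $G$-ghost for all $\xi\in\Ext^1(\calo_t,\calo_t)$.
\end{lemma}

\begin{proof}
By derived Morita theory \cite{To}, the dg functor $\Hom(G,\Theta-)$ has the
form $\mathrm R\Gamma(Q\otimes-)$ for a quasi-coherent complex $Q\cong Q[2]$.
The diagonal of $T$ lies in the thick subcategory generated by some
$E\boxtimes E'$ with $E,E'\in D^b(T)$. So $Q$ lies in the thick subcategory
generated by $\mathrm R\Gamma(Q\otimes E)\otimes E'$. The first factor has
finite-dimensional cohomology in each degree, because the singularity is
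isolated. Hence $Q$ has coherent cohomology sheaves.

By periodicity these sheaves are all free on one non-empty affine open set, and
there $Q$ is a sum of shifts of $\calo$. For $t$ in that set, $Q\otimes\xi$ is a
sum of shifts of $\xi$, and so induces zero on cohomology.
\end{proof}

The construction of $A$ in the next lemma follows Abdulali \cite{Ab}.

\begin{lemma}\label{lem:cycle}
Assume that every rational Hodge class on a CM abelian variety is a rational
combination of classes of subvarieties. Then there are an abelian variety $A$,
an object $\mathcal F\in D^b(A\times X)$ and a class $\kappa\in H^m(A,\calo_A)$
whose image under the correspondence $\mathrm{ch}(\mathcal F)\sqrt{\mathrm{td}}$
spans $V(-w)$.
\end{lemma}

\begin{proof}
Let $L_0\geq3$ be the least common multiple of the $a_i$. The sum of the $V(tw)$
over $t\in(\ZZ/L_0)^\times$ comes from a rational Hodge structure $V$ of rank
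one over the CM field $K=\QQ(\mu_{L_0})$. The fractional part of $t/a_i$ lies
between $1/a_i$ and $1-1/a_i$, so $s\leq|tw|\leq n-s$. By (a), the Tate twist
$V'=V\otimes\QQ(s-1)$ has weight $m$, and its type at an embedding $\sigma$ of
$K$ is $(p_\sigma,m-p_\sigma)$ with $0\leq p_\sigma\leq m$. The line $V(-w)$
acquires type $(0,m)$.

Since $p_\sigma+p_{\bar\sigma}=m$, the function $p$ is a sum of $m$ indicator
functions of CM types of $K$. Let $A_1,\dots,A_m$ be abelian varieties of these
types, and let $A$ be their product. Then
$V'\cong H^1(A_1,\QQ)\otimes_K\dots\otimes_KH^1(A_m,\QQ)$, so there is a
surjection of Hodge structures $H^m(A,\QQ)\to V'$. It is given by a Hodge class
$z\in H^*(A,\QQ)\otimes V$, and it sends some $\kappa\in H^{0,m}(A)$ to a
generator of $V(-w)$.

By (a), the cohomology of $A\times X$ is spanned by images of algebraic
correspondences from CM abelian varieties. Hodge classes lift along surjections
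of polarizable Hodge structures, so $z$ is algebraic. A non-zero multiple of $z$
is therefore $\mathrm{ch}(\mathcal F)$ for some $\mathcal F$. Multiplication by
$\sqrt{\mathrm{td}}$ does not change this class, since $\mathrm{td}_A=1$ and the
hyperplane class kills $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(iii)]
Take $A$, $\mathcal F$ and $\kappa$ from Lemma~\ref{lem:cycle}, and let $T$ be
the dual abelian variety. Let $\Theta$ be the composite
\[
D^b(T)\to D^b(A)\to D^b(X)\to\mathcal G\to\uMCM(\CC[\![y]\!]/(F))
\]
of Mukai's equivalence, the functor with kernel $\mathcal F$, the embedding in
(c), and completion. Fix $G$, and choose $t$ by Lemma~\ref{lem:generic}.

The first functor sends $\calo_t$ to a line bundle
$P\in\operatorname{Pic}^0(A)$, and $\Ext^*(P,P)=H^*(A,\calo_A)$ is generated in
degree one. So $\kappa$ defines an endomorphism $h$ of $\Theta(\calo_t)$, of
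degree $m$, which is a sum of composites of $m$ $G$-ghosts.

The Hochschild class of $\kappa\colon\calo_A\to\calo_A[m]$ is $\kappa$ itself.
By (b) the same holds for $\kappa\colon P\to P[m]$, since $\mathrm{ch}(P)=1$,
and its image in $\HH_{-m}(X)$ spans $V(-w)$. As $m\neq0$, facts (c) and (d)
show that $\tau(h)\,dy$ is non-zero and has the character of $V(-w)$. So
$\tau(h)$ is a non-zero multiple of $\prod y_i^{L-w_i-1}$. Then
$\tau(uh)=u\tau(h)$ is a non-zero multiple of $\prod y_i^{L-2}$, and therefore
$uh\neq0$. By Lemma~\ref{lem:ghost}, $u\notin\fa_{m-1}(F)$.
\end{proof}

\section{Examples}

\begin{example}
For $x_1^5+\dots+x_5^5$, the Loewy length bound of \cite{BFK1} is $31$,
Theorem~\ref{thm:DL2} gives $12$, and Theorem~\ref{thm:resolve} gives $4$. The
dimension is $3$. For a sum of $n$ cubes it is $\lfloor n/3\rfloor$. In general
the dimension equals $\dim R=n-1$ if and only if $\sum1/a_i\leq1/2$. None of
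this uses Section~\ref{sec:integral}.

The exponents $(3,3,5,5,5,5,30)$ have $\hc=4$, and Theorem~\ref{thm:B}(ii) does
not apply to them. Part (i) shows that the dimension is $3$ or $4$, and under
the assumptions of part (iii) it is $4$.
\end{example}

\begin{example}
Sometimes the moves can be found by hand. For $x^4+y^4+z^4$, apply
Proposition~\ref{prop:moves}(iv) with $d=2$ to one entry and with $d=3$ to
another. Then increase $5/8$ or $5/12$, or cancel, as allowed by (i) and (iii).
Since $5/12\geq3/8$, we obtain
\[
\lambda(\tfrac14,\tfrac14,\tfrac14)
=\lambda(\tfrac14,\tfrac18,\tfrac58,\tfrac1{12},\tfrac5{12},\tfrac34)
\leq\lambda(\tfrac14,\tfrac18,\tfrac58,\tfrac1{12},\tfrac38,\tfrac34)
=\lambda(\tfrac18,\tfrac1{12})\leq1 .
\]
Thus the bound for this surface comes from the curve $x^8+y^{12}$. It agrees
with the graded value in \cite{El}.
\end{example}

\begin{example}
For the $E_8$ curve $x^3+y^5$ we have $a\hc/2=7/3$. So $\Sigma_3$ is the whole
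category and $\Sigma_2$ is not, while the Herzog--Popescu exponent is $4$.

Dugas and Leuschke \cite[Question 4.9]{DL} raise the problem of finding a MCM
$R_r$-module $M$ such that $\prod y_i^{a_i-2}$ does not kill $\Ext^1(M,-)$.
Suppose that $f_0$ is a Brieskorn--Pham polynomial of central charge $\hc_0$. By
Theorem~\ref{thm:A}, such a module exists if $\hc_0>\sum_{i=1}^r(1-2/a_i)$, and
none exists if $\hc_0<\sum_{i=1}^r(1-2/a_i)$.
\end{example}

\end{document}
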